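\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\partial}
\newcommand{\hil}{\textsf{H}}
\newcommand{\cZ}{\mathcal Z}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{TA}{Theorem A}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[The quartic BO equation]{On the quartic Benjamin-Ono equation at and above the critical regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the generalized Benjamin-Ono equation with nonlinearity $u^3\p_xu$. We prove that every small datum in the scale invariant space $\dot H^{1/6}(\R)$ has a global solution, and that this solution scatters if the datum also lies in $L^2(\R)$. For data of any size we prove local existence in $\dot H^{1/6}(\R)$, and local well-posedness with a locally Lipschitz flow in $H^{1/4}(\R)$. The exponent $1/4$ is optimal, since below it the flow is not uniformly continuous near the origin. Previous results required more than $1/3$ of a derivative.
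\end{abstract}
\maketitle

\section{Introduction}

We consider real valued solutions of the initial value problem (IVP) for the generalized Benjamin-Ono equation
\begin{equation}\label{gbo}
\begin{cases}
\p_tu-\p_x^2\hil u+u^k\p_xu=0,\qquad x,t\in\R,\quad k\in\Z^+,\\
u(x,0)=u_0(x).
\end{cases}
\end{equation}
The Hilbert transform $\hil$ has symbol $-i\operatorname{sgn}\xi$, so $D_x=\hil\p_x$ has symbol $|\xi|$. For $k=1$ this is the internal wave model of Benjamin \cite{Be} and Ono \cite{On}. The scaling $u\mapsto\lambda^{1/k}u(\lambda x,\lambda^2t)$ preserves the equation and the norm of $\dot H^{s_k}(\R)$, where $s_k=1/2-1/k$.

For $k=1$ the IVP is globally well-posed in $L^2$ \cite{IK}, and even in $H^s$ for $s>-1/2$ \cite{KLV}. For $k=2$ it is well-posed in $H^{1/2}$ \cite{KeTa}. For higher powers, the works of Kenig, Ponce and Vega \cite{KPV}, Molinet and Ribaud \cite{MR1,MR2}, Burq and Planchon \cite{BP} and Vento \cite{V1,V2} led to the following result.

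\begin{TA}[\cite{MR1,V2}]
If $k\ge4$, the IVP \eqref{gbo} is locally well-posed in $\dot H^{s_k}(\R)$, and globally for small data. If $k=3$, it is locally well-posed in $H^s(\R)$ for $s>1/3$.
\end{TA}

Thus $k=3$ is the only $L^2$-supercritical power for which the critical exponent, here $s_3=1/6$, has not been reached. The proofs of Theorem A pair Kato's smoothing effect with a maximal function estimate in $L^k_xL^\infty_t$, which has a scale invariant form only for $k\ge4$. For $k=3$ scattering is known for small data in weighted spaces \cite{HN} but, to our knowledge, in no unweighted Sobolev space. By contrast, the critical small data theory of the quartic KdV equation is due to Tao \cite{T2}. See \cite{CLS} for equations with stronger dispersion, and \cite{KK} for large data scattering when $k\geq4$ is even and the sign is defocusing.

From now on $k=3$. Our main result reaches the critical space.

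\begin{theorem}\label{Th1}
There are $\epsilon_0,C>0$ such that the following holds for every $u_0\in\dot H^{1/6}(\R)$.

{\rm(i)} For some $T>0$ the IVP \eqref{gbo} has a solution
\[
u\in C([-T,T]:\dot H^{1/6}(\R))\cap L^9(\R\times[-T,T])
\]
which is a limit in $L^9_{loc}$ of smooth solutions.

{\rm(ii)} If $\|u_0\|_{\dot H^{1/6}}\le\epsilon_0$, the solution can be taken global, with
\[
\sup_{t\in\R}\|u(t)\|_{\dot H^{1/6}}+\|u\|_{L^9(\R^2)}\le C\|u_0\|_{\dot H^{1/6}}.
\]

{\rm(iii)} If, in the situation of {\rm(ii)}, $u_0\in H^s(\R)$ with $1/6\le s\le2$, then $\sup_t\|u(t)\|_{H^s}\le C\|u_0\|_{H^s}$, and there are $u_\pm\in H^s(\R)$ such that
\[
\lim_{t\to\pm\infty}\|u(t)-e^{t\p_xD_x}u_\pm\|_{H^s}=0.
\]
\end{theorem}

Only the critical norm has to be small in (iii). The next two theorems identify the threshold for Lipschitz dependence on the data. It is neither $1/3$ nor the scaling exponent.

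\begin{theorem}\label{Th2}
Let $1/4\le s\le2$ and $R>0$. There is $T=T(R)>0$ such that the data-solution map, defined for smooth data, extends uniquely to a locally Lipschitz map
\[
\{u_0\in H^s(\R):\|u_0\|_{H^{1/4}}<R\}\longrightarrow C([-T,T]:H^s(\R)).
\]
On the set $\{u_0\in H^s(\R):\|u_0\|_{\dot H^{1/6}}<\epsilon_0\}$ the same is true for every $T$.
\end{theorem}

\begin{theorem}\label{Th3}
Let $0<s<1/4$. There is $C>0$ such that for every $a>0$ one can find $t_j\to0$ and smooth solutions $u_j,\tilde u_j$ on $[0,t_j]$, whose data have $H^s$ norm at most $Ca$, with
\[
\|u_j(0)-\tilde u_j(0)\|_{H^s}\to0,\qquad \|u_j(t_j)-\tilde u_j(t_j)\|_{H^s}\ge a/C.
\]
\end{theorem}

\begin{remark}
(a) For $s\ge1/4$ the solution is unique among limits of smooth solutions. We do not prove uniqueness or continuous dependence for $1/6\le s<1/4$. The restriction $s\le2$ serves only to fix constants. At $s=s_k$, failure of uniform continuity was shown in \cite{BL} by means of solitary waves, which are not small.

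(b) It is asserted in \cite{V1} that for $k=3$ the flow map is not $C^4$ in $H^s$ for any $s<1/3$, which suggested that Theorem A was optimal. For $s\ge1/4$ the quartic Picard iterate is in fact bounded; see Remark \ref{picard}.

(c) Isaza, Linares and Ponce \cite{ILP} showed that one-sided regularity of a datum in $H^{3/2}$ spreads instantly to the left, locally in time when $k\ge3$. By Theorems \ref{Th1} and \ref{Th2}, for $k=3$ their result applies for all positive times once $\|u_0\|_{\dot H^{1/6}}<\epsilon_0$.

(d) A wave packet $\psi$ of frequency $N$ that crosses a long wave $v$ obeys, to first approximation, a cubic Schr\"odinger equation with coupling $Nv$. The strength of this interaction is $N^{1/2}\|v\|_{L^2}\|\psi\|_{L^2}^2$. It is unbounded on every ball of $H^s$ when $s<1/4$, so Theorem \ref{Th1} is not a perturbative result.

We prove it by propagating only $L^2$ norms and bilinear $L^2$ estimates. The latter come from weighted energy identities in which the moving cut-off used in \cite{ILP} is replaced by the primitive of a mass density. These are the interaction identities of \cite{CKSTT}, in the form given by Planchon and Vega \cite{PV}. The idea of combining them with corrected densities and frequency envelopes \cite{T1} in a bootstrap is due to Ifrim and Tataru \cite{IT}, who use a defocusing sign to control an $L^6$ norm. Here there is no such sign. The new point is that no $L^6$ bound is needed. The bilinear estimates control $\iint|\psi|^8$ and $\iint|v|^3|\psi|^2$, and these two quantities control $v\psi^2$ in $L^2$ exactly at the critical regularity.
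\end{remark}

Section 2 contains the bilinear identity and the multilinear estimates. The three theorems are proved in sections 3, 4 and 5.

\section{Preliminaries}

After multiplying $u$ by a constant, the equation becomes
\begin{equation}\label{eq}
\p_tu-\p_xD_xu+\p_x(u^4)=0.
\end{equation}
Since $u(-x,-t)$ is also a solution, we work on $I=[0,T]$. We write $\|\cdot\|_p$ for the norm of $L^p(\R\times I)$, and $L^qL^p$ for $L^q(I:L^p(\R))$. A real function is called \emph{smooth} if it belongs to $C^1(I:H^\infty)$. By the classical energy method (see \cite{ABFS}), each real $u_0\in H^\infty$ has a unique smooth solution. It conserves the $L^2$ norm and continues as long as its $H^2$ norm stays bounded.

Fix an even $\chi\in C_0^\infty((-2,2))$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The letters $n,N,K$ denote elements of $2^{\Z}$. The operator $P_{\le N}$ has symbol $\chi(\xi/N)$, and $P_N=P_{\le N}-P_{\le N/2}$. We write $z_{\le N}=P_{\le N}z$ and $z_N=P_Nz$, and $z_N^+$ is the positive frequency part of $z_N$. On positive frequencies the linear part of \eqref{eq} is $S=\p_t+i\p_x^2$. A \emph{free wave} is an $L^2$ solution of $Sf=0$. The \emph{spectrum} of a function is the support of its Fourier transform in $x$.

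\medskip\noindent\underline{Envelopes}.
An \emph{envelope} is a positive sequence with $d_N/8\le d_{2N}\le d_N$. It \emph{dominates} $\phi$ if $\|\phi_N\|_{L^2}\le d_N$ for all $N$. We associate with it the sequence $c_N=N^{-1/6}\sup_{n\le N}n^{1/3}d_n$, which satisfies
\begin{equation}\label{env}
N^{1/6}d_N\le c_N\le N^{1/6}\sup_nd_n,\qquad c_K\le\max(K/N,N/K)^{1/6}c_N.
\end{equation}
Any $\phi\ne0$ is dominated by $d_N[\phi]=\sup_n\min(1,(n/N)^3)\|\phi_n\|_{L^2}$. For this envelope and $1/6\le s\le2$,
\begin{equation}\label{env2}
d_N\le\|\phi\|_{L^2},\qquad \|N^sd_N\|_{\ell^2}\le C\|\phi\|_{\dot H^s},\qquad\|c_N\|_{\ell^2}\le C\|\phi\|_{\dot H^{1/6}}.
\end{equation}
In sections 2 to 4 we fix $A\ge1$ and an envelope with $\|c_N\|_{\ell^2}\le A$. Constants in $\lesssim$ depend only on $A$. In particular they do not depend on $T$.

\medskip\noindent\underline{The bilinear identity}.
Set
\[
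\rho^0[f]=|f|^2,\qquad\rho^1[f]=2\operatorname{Im}(\bar f\p_xf),\qquad\rho^2[f]=4|\p_xf|^2-\p_x^2|f|^2.
\]
Free waves satisfy $\p_t\rho^j=\p_x\rho^{j+1}$ for $j=0,1$. Integration by parts gives
\begin{equation}\label{PV}
\int\big(\rho^0[f]\rho^2[g]+\rho^2[f]\rho^0[g]-2\rho^1[f]\rho^1[g]\big)dx=4\int|\p_x(f\bar g)|^2dx.
\end{equation}
We combine this with a standard lemma of div-curl type.

\begin{lemma}\label{divcurl}
Let $\alpha,\beta,\alpha',\beta'\in C(I:W^{1,1})$ satisfy $\p_t\alpha-\p_x\beta=G$ and $\p_t\alpha'-\p_x\beta'=G'$. Then
\[
\Big|\iint(\alpha\beta'-\beta\alpha')\Big|\le2\big(\|\alpha\|_{L^\infty L^1}+\|G\|_1\big)\big(\|\alpha'\|_{L^\infty L^1}+\|G'\|_1\big).
\]
\end{lemma}

\begin{proof}
Differentiate $\iint_{y<x}\alpha(x,t)\alpha'(y,t)\,dxdy$ in $t$ and integrate over $I$.
\end{proof}

Apply the lemma with $(\alpha,\alpha')=(\rho^0[f],\rho^1[g])$ and with $(\rho^0[g],\rho^1[f])$, and add. For free waves with spectra in $[0,2N]$ this gives, with an absolute constant $C_*$,
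\begin{equation}\label{free}
\|\p_x(f\bar g)\|_2\le C_*N^{1/2}\|f(0)\|_{L^2}\|g(0)\|_{L^2}.
\end{equation}

Let $\cZ$ be a set of at most three smooth functions. An \emph{$N$-wave} is either a spatial translate of $z_N^+$ with $z\in\cZ$, or a free wave with spectrum in $[N/2,2N]$ and $L^2$ norm at most $d_N$. Our bootstrap hypothesis is that
\begin{equation}\tag{H}\label{H}
\|f\|_{L^\infty L^2}\le3d_N,\qquad\|\p_x(f\bar g)\|_2\le\Gamma N^{1/2}d_Nd_{N'}
\end{equation}
for all $N'\le N$, all $N$-waves $f$ and all $N'$-waves $g$. The absolute constant $\Gamma$ is chosen in Proposition \ref{close}.

\medskip\noindent\underline{Multilinear forms}.
For $\xi\in\R^m$ put $\Xi=\sum\xi_j$ and $\Omega=\sum\xi_j|\xi_j|$. For $b\in C_0^\infty(\R^m)$ define
\[
\Lambda_b^K(z^1,\dots,z^m)(x)=(2\pi)^{-m}\int e^{ix\Xi}\,b(\xi/K)\prod_j\widehat{z^j}(\xi_j)\,d\xi.
\]
This is an \emph{average} of products of translates of the $z^j$, meaning an integral against a complex measure whose total variation is bounded independently of $K$. Since \eqref{H} allows independent translations, we may estimate such a form as an ordinary product. Only finitely many symbols $b$ will occur.

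We shall localize these forms as follows. Given $\xi^0\in\operatorname{supp}b$, choose a dyadic $\delta>0$ such that $100m\delta$ is less than every nonzero number among
\[
1,\qquad|\xi_j^0|,\qquad\big||\xi_i^0|-|\xi_j^0|\big|,\qquad|\Xi(\xi^0)|.
\]
If $\Omega(\xi^0)\ne0$, we also require that $\Omega\ne0$ on the cube $\max_j|\xi_j-\xi_j^0|\le\delta$. The interiors of finitely many such cubes cover $\operatorname{supp}b$. A partition of unity $\{\theta\}$ then splits $\Lambda_b^K$ into \emph{pieces} $\Lambda^K_{\theta b}$, each with a \emph{center} $\xi^0$.

In a piece we may apply the multiplier $\chi((\xi-K\xi_j^0)/(\delta K))$ to the $j$-th argument. If $\xi_j^0\ne0$ the result is called a \emph{high factor} and is denoted by $\psi$. It is an average of $n$-waves with $n\sim K$, or the conjugate of one. If $\xi_j^0=0$ the result is $z_{\le\delta K}$. More generally, a \emph{low factor} is a sum $v=\sum_{n\le\delta K}v_n$, where $v_n$ is an average of $n$-waves and their conjugates with total variation $\omega_n\lesssim1$. Its \emph{size} is
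\[
\nu(v)=\|\omega_nc_n\|_{\ell^3}\lesssim1.
\]
For instance, an $n$-wave has size $c_n$, and $K^{-1}\p_xz_{\le\delta K}$ has size $\lesssim c_K$ by \eqref{env}. Two factors of a piece are \emph{separated} if $|\xi_i^0|\ne|\xi_j^0|$.

\begin{lemma}\label{basic}
Assume \eqref{H}. Let $\psi,\psi'$ be high factors and $v$ a low factor of a piece at scale $K$. Write $d=d_K$, $c=c_K$, $\nu=\nu(v)$. Then:
\begin{itemize}
\item[(a)] $\|\psi\|_\infty+\|v\|_\infty\lesssim K^{1/3}c$;
\item[(b)] $\|\p_x(\psi\psi')\|_2\lesssim K^{1/2}d^2$ if the spectra of $\psi,\psi'$ have opposite signs, and $\|\psi\psi'\|_2\lesssim K^{-1/2}d^2$ if $\psi,\psi'$ are separated;
\item[(c)] $\|\psi\|_8^4\lesssim K^{1/2}d^4$;
\item[(d)] $\iint|v|^3|\psi|^2\lesssim\nu^3K^{-1}d^2$;
\item[(e)] $\|v\psi\psi'\|_2\lesssim\nu K^{-1/6}d^2$;
\item[(f)] a product of three factors, two of which are separated, has $L^2$ norm $\lesssim K^{-1/3}d$.
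\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from Bernstein's inequality and $\sum_{n\le K}n^{1/2}d_n\lesssim K^{1/3}c$. The first half of (b) is \eqref{H}. In the second half we may conjugate one factor so that the signs are opposite. The spectrum of the product is then at distance $\gtrsim K$ from $0$, and Plancherel's theorem applies. The same argument gives
\begin{equation}\label{trans}
\|v_n\psi\|_2\lesssim\omega_nK^{-1/2}d\,d_n.
\end{equation}

For (c) let $\rho=|\psi|^2$. At each time $\|\rho\|_{L^\infty}^{3/2}\lesssim\int\rho^{1/2}|\p_x\rho|\,dx$, and therefore
\[
\int\rho^4dx\le\|\rho\|_{L^1}\|\rho\|^3_{L^\infty}\lesssim\|\rho\|_{L^1}^2\|\p_x\rho\|_{L^2}^2.
\]
Now integrate in time and use (b).

For (d) put $\gamma_n=\omega_nc_n$. By Bernstein's inequality and \eqref{trans},
\begin{align*}
\iint|v|^3|\psi|^2&\lesssim\sum_{n_1\le n_2\le n_3}\|v_{n_1}\|_\infty\|v_{n_2}\psi\|_2\|v_{n_3}\psi\|_2\\
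&\lesssim\frac{d^2}K\sum_{n_1\le n_2\le n_3}\Big(\frac{n_1}{n_2}\Big)^{1/3}\Big(\frac{n_2}{n_3}\Big)^{1/6}\gamma_{n_1}\gamma_{n_2}\gamma_{n_3}\lesssim\frac{d^2}K\sum_n\gamma_n^3.
\end{align*}
Part (e) follows from (c), (d) and
\[
\iint|v|^2|\psi|^4\le\Big(\iint|v|^3|\psi|^2\Big)^{2/3}\Big(\iint|\psi|^8\Big)^{1/3}.
\]
For (f), recall that $K^{1/6}d\le c\le A$. Use (a) and (b) if there is no low factor, (e) if there is one, and (a) and (d) if there are two.
\end{proof}

Let $\xi^0\in\R^5\setminus\{0\}$ with $\Xi(\xi^0)=0$. Up to a permutation it has one of four types:
\begin{itemize}
\item[I.] $(\kappa,-\kappa,0,0,0)$;
\item[II.] $(\kappa,-\kappa,\kappa,-\kappa,0)$;
\item[III.] $(\kappa,\kappa,\kappa,-\kappa,-2\kappa)$ or $(\kappa,\kappa,\kappa,\kappa,-4\kappa)$, and then $\Omega(\xi^0)\ne0$;
\item[IV.] the entries split into a pair of nonzero entries with different moduli, and a triple whose moduli are not all equal.
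\end{itemize}
Indeed, exactly two nonzero entries give I, and four nonzero entries of equal modulus give II or III. In the remaining cases there are two nonzero entries of different moduli. If some entry vanishes, any such pair gives IV. If none vanishes, order the moduli increasingly. Then the first differs from the fourth and the second from the fifth, which gives IV.

By Lemma \ref{basic} and H\"older's inequality, the five factors of a piece satisfy
\begin{align}
\text{type I:}&\quad\|vv'v''\psi\psi'\|_1\lesssim\nu(v)K^{-1}d_K^2,\label{tI}\\
\text{type II:}&\quad\|v\,\psi''\psi'''\,\p_x(\psi\psi')\|_1\lesssim\nu(v)c_K^2d_K^2,\label{tII}\\
\text{type IV:}&\quad\|\text{product of the factors}\|_1\lesssim c_KK^{-1}d_K^2.\label{tIV}
\end{align}
In \eqref{tII} the spectra of $\psi,\psi'$ have opposite signs. We used (d) for \eqref{tI}, (b) and (e) for \eqref{tII}, and (b) and (f) for \eqref{tIV}.

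\begin{lemma}\label{high}
Assume \eqref{H}. Let $\Pi=z^1z^2z^3z^4$ with $z^j\in\cZ$, and $\Pi^K=\prod_jz^j_{\le K}$. Then
\begin{equation}\label{quartic}
\|P_N\Pi\|_2\lesssim d_N.
\end{equation}
Moreover, there is an absolute dyadic constant $C_0$ such that every $n$-wave $f$ with $N/8\le n\le8N$ satisfies
\begin{equation}\label{hh}
\|f\,\p_xP_{\le8N}(\Pi-\Pi^{C_0N})\|_1\lesssim c_Nd_N^2.
\end{equation}
\end{lemma}

\begin{proof}
We have $\Pi^K-\Pi^{K/2}=\Lambda_b^K(z^1,\dots,z^4)$ for a fixed $b$ that vanishes near $0$. Each piece is bounded by averages of $|\psi|^4+|v|^3|\psi|$. Now $\|\psi\|_8^4\lesssim c_K^3d_K$, and
\[
\|v^3\psi\|_2\lesssim\sum_{n_1\le n_2\le n_3}\|v_{n_1}\|_\infty\|v_{n_2}\|_\infty\|v_{n_3}\psi\|_2\lesssim d_K\sum_{n\le K}(n/K)^{1/2}c_n^3.
\]
Only $K\ge N/16$ contribute to $P_N\Pi$, and for these $d_K\lesssim d_N$. Summing in $K$ gives \eqref{quartic}.

Choose $C_0$ so large that, for $K>C_0N$, the operator $P_{\le8N}$ annihilates the pieces with $\Xi(\xi^0)\ne0$, and $f$ is a low factor for the other pieces. Its size is $\lesssim c_N$, and $(\xi^0,0)$ has type I, II or IV.

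The kernel of $\p_xP_{\le8N}$ has $L^1$ norm $\lesssim N$. Hence types I and IV contribute $\lesssim(N/K)(c_N+c_K)d_K^2$. For type II we group the four high factors in two pairs of opposite signs and let $\p_x$ fall on the pairs. By \eqref{tII} the contribution is $\lesssim c_Nc_K^2d_K^2$. Summing in $K$ and using \eqref{env} gives \eqref{hh}.
\end{proof}

\section{Proof of Theorem \ref{Th1}}

\noindent\underline{Step 1. Corrected conservation laws}.
A \emph{quintic term at frequency $N$} is a finite sum of forms $\Lambda_b^N(z^1,\dots,z^5)$, $z^j\in\cZ$, such that every point of $\operatorname{supp}b$ has at least two nonzero coordinates. By Lemma \ref{basic}(a), for such a term $B$,
\begin{equation}\label{quintic}
N^{-1}|B|\ \text{ is bounded by averages of }\ c_N^3|\psi\psi'|.
\end{equation}
In particular $N^{-1}\|B\|_{L^\infty L^1}\lesssim c_N^3d_N^2$.

\begin{proposition}\label{law}
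Assume \eqref{H}, and let $u\in\cZ$ solve \eqref{eq}. Let $a\in C_0^\infty(\R^2)$ be a fixed symmetric symbol supported in $1/8\le|\xi_1|,|\xi_2|\le8$. Then
\[
\Lambda_a^N(u,\p_x(u^4))=N^{-1}\p_tB+\p_xR+G,\qquad\|G\|_1\lesssim c_Nd_N^2,
\]
where $B$ and $R$ are quintic terms at frequency $N$.
\end{proposition}

\begin{proof}
By \eqref{hh} we may replace $u^4$ by $(u_{\le C_0N})^4$. The left side becomes $iN\Lambda_\sigma^N(u,\dots,u)$, where
\begin{equation}\label{sigma}
\sigma(\xi)=\frac15\prod_{l=1}^5\chi(\xi_l/C_0)\sum_{j=1}^5(\Xi-\xi_j)\,a(\xi_j,\Xi-\xi_j).
\end{equation}
Every point of $\operatorname{supp}\sigma$ has at least two nonzero coordinates. When $\Xi=0$ the sum equals $-\sum\xi_ja(\xi_j,-\xi_j)$. The function $\kappa a(\kappa,-\kappa)$ is odd, so $\sigma$ vanishes at all points of types I and II. We now treat each piece according to its center $\xi^0$.

If $\Xi(\xi^0)\ne0$, the piece equals $\p_x\Lambda^N_{\theta\sigma/\Xi}$ and contributes to $\p_xR$.

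For type I, use the linear coordinates $(\xi_1,\Xi,\xi_3,\xi_4,\xi_5)$. Since $\sigma$ vanishes when the last four do, Taylor's formula gives smooth $r,q_j$ with
\[
\sigma=\Xi r+\xi_3q_3+\xi_4q_4+\xi_5q_5.
\]
The first term contributes to $\p_xR$. In each of the others a derivative falls on a low factor $v$. As $N^{-1}\p_xv$ has size $\lesssim c_N$, \eqref{tI} allows us to put these terms in $G$.

For type II we obtain in the same way
\[
\sigma=\Xi r+(\xi_1+\xi_2)q_1+(\xi_2+\xi_3)q_2+(\xi_3+\xi_4)q_3.
\]
The first term contributes to $\p_xR$, and the others to $G$ by \eqref{tII}.

For type III put $b=\theta\sigma/\Omega$. By \eqref{eq},
\[
iN\Lambda^N_{\theta\sigma}(u,\dots,u)=N^{-1}\p_t\Lambda_b^N(u,\dots,u)+N^{-1}\sum\Lambda_b^N(u,\dots,\p_x(u^4),\dots,u).
\]
By \eqref{quartic} and Lemma \ref{basic}(c), the last term has $L^1$ norm $\lesssim N^{1/2}d_N^5\le c_N^3d_N^2$.

Pieces of type IV contribute to $G$ by \eqref{tIV}.
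\end{proof}

Suppose $\p_tz-\p_xD_xz+\p_x\Pi=0$, where $\Pi$ is a sum of products of four elements of $\cZ$. We have $\rho^j[z_N^+]=N^j\Lambda^N_{a_j}(z,z)$ with symbols $a_j$ as in Proposition \ref{law}. Hence
\begin{equation}\label{source}
\p_t\rho^j[z_N^+]-\p_x\rho^{j+1}[z_N^+]=-2N^j\Lambda^N_{a_j}(z,\p_x\Pi),\qquad j=0,1.
\end{equation}
For short times we also have, by \eqref{quartic},
\begin{equation}\label{short}
\|\Lambda^N_{a_j}(z,\p_x\Pi)\|_1\lesssim NT^{1/2}d_N^2.
\end{equation}
We call $z$ \emph{$\epsilon$-conservative} if, for all $N$ and $j=0,1$, the right side of \eqref{source} can be written as
\[
N^j(N^{-1}\p_tB^j+\p_xR^j+G^j),\qquad\|G^j\|_1\lesssim\epsilon d_N^2,
\]
with quintic terms $B^j,R^j$ that vanish unless $c_N\le\epsilon$. By Proposition \ref{law} and \eqref{short}, under \eqref{H} a solution of \eqref{eq} is $\epsilon$-conservative as soon as
\begin{equation}\label{small}
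\min(c_N,NT^{1/2})\le\epsilon\quad\text{for all }N.
\end{equation}

\medskip\noindent\underline{Step 2. Closing the bootstrap}.

\begin{proposition}\label{close}
There are an absolute constant $\Gamma$ and $\epsilon=\epsilon(A)>0$ with the following property. Suppose that $(d_N)$ dominates $z(0)$ for each $z\in\cZ$. Suppose also that all $z\in\cZ$ are $\epsilon$-conservative on any interval $[0,T']\subset I$ on which \eqref{H} holds. Then \eqref{H} holds on $I$.
\end{proposition}

\begin{proof}
Assume \eqref{H} on $[0,T']$. We first show that it holds there with $2$ and $\Gamma/2$ in place of $3$ and $\Gamma$. Let $f$ be an $N$-wave and $g$ an $N'$-wave, $N'\le N$. For a free wave we take $B^j=R^j=G^j=0$. Set
\[
\alpha^j=\rho^j[f]-N^{j-1}B^j,\qquad\beta^j=\rho^{j+1}[f]+N^jR^j,
\]
so that $\p_t\alpha^j-\p_x\beta^j=N^jG^j$. Integrating with $j=0$ and using \eqref{quintic}, we get $\|f\|_{L^\infty L^2}\le2d_N$ for small $\epsilon$.

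Define $\alpha'^j,\beta'^j$ from $g$ in the same way. Apply Lemma \ref{divcurl} to $(\alpha^0,\alpha'^1)$ and to $(\alpha'^0,\alpha^1)$, add, and use \eqref{PV}. For small $\epsilon$ the result is
\begin{equation}\label{mor}
\|\p_x(f\bar g)\|_2^2\le C_1Nd_N^2d_{N'}^2+N^2\sum\Big|\iint XY\Big|,
\end{equation}
with $C_1$ independent of $\Gamma$ and $A$. The sum is finite. Each $X$ is either one of the quadratic terms $N^{-j}\rho^j[f]$, or $N^{-1}$ times a quintic term at frequency $N$. The same holds for $Y$, with $g$ and $N'$. At least one of $X,Y$ is quintic. We claim that
\begin{equation}\label{err}
N\Big|\iint XY\Big|\lesssim\epsilon\,d_N^2d_{N'}^2.
\end{equation}

If $N/N'$ exceeds a large absolute constant, this follows from \eqref{quintic} and \eqref{trans}. Otherwise $c_N\lesssim\epsilon$, and $XY$ is a form at scale $N$ with seven or ten arguments. Split it into pieces. Each has at least four high factors. Write $d=d_N$ and $c=c_N$.

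With ten factors, Lemma \ref{basic} bounds the left side of \eqref{err} by
\[
N^{-1}\big(\|v\|_\infty^4\|v\psi^2\|_2^2+\|\psi\|_\infty^2\|\psi\|_8^8\big)\lesssim c^4d^4.
\]
With seven factors, we must bound the integral of their product by $cd^4$. Only centers with $\Xi(\xi^0)=0$ contribute. If exactly four factors are high, we use
\[
\|v\|_\infty\|v\psi\psi'\|_2^2\lesssim cd^4.
\]
If at least five are high, we can split the factors into four high ones and a triple that contains two separated ones. When all seven are high, this is because an odd number of nonzero reals of equal modulus cannot sum to zero. Parts (c) and (f) of Lemma \ref{basic} then give the bound
\[
N^{1/2}d^4\cdot N^{-1/3}d\le cd^4.
\]
This proves \eqref{err}. Take $\Gamma=4C_1^{1/2}+18C_*$ and then $\epsilon$ small. The improved bounds follow.

Finally, $d_N\ge d_1\min(1,N^{-3})$ and the elements of $\cZ$ are smooth. So there is $\tau>0$ such that $\|Sz_N^+\|_{L^1(J:L^2)}\le d_N$ for all $N$, all $z\in\cZ$ and all intervals $J\subset I$ with $|J|\le\tau$. On $J=[T',T'+\tau]\cap I$, Duhamel's formula and \eqref{free} give \eqref{H} with constants $3$ and $9C_*$. Thus \eqref{H} holds on $[0,T']\cup J$. Starting from $T'=0$, we cover $I$ in finitely many steps.
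\end{proof}

Consequently, if $u_0\in H^\infty$ is dominated by $(d_N)$ and \eqref{small} holds with $\epsilon=\epsilon(A)$, then the smooth solution exists on $I$ and satisfies \eqref{H}. For the existence, apply the proposition with the smaller envelope $d[u_0]$. By \eqref{env2} this bounds the $H^2$ norm on the part of $I$ where the solution is defined.

\medskip\noindent\underline{Step 3. Parts (i) and (ii)}.
Let $0\ne u_0\in\dot H^{1/6}$ and $d=d[u_0]$. Since $c_N\to0$ as $N\to\infty$, \eqref{small} holds for some $T>0$. If $\|u_0\|_{\dot H^{1/6}}\le\epsilon_0$ with $\epsilon_0$ small, we may take $A=1$, and \eqref{small} holds for all $T$.

The data $(P_{\le2^j}-P_{\le2^{-j}})u_0$ are dominated by $d$, so their solutions $u^{(j)}$ satisfy \eqref{H}. Interpolation between (a) and (c) of Lemma \ref{basic} gives
\[
\|u^{(j)}_N\|_{L^\infty\dot H^{1/6}}+\|u_N^{(j)}\|_9\lesssim c_N.
\]
By the Littlewood-Paley inequality, $\sum_Nu_N^{(j)}$ converges in both spaces, uniformly in $j$. By \eqref{quartic}, $\p_tu_N^{(j)}$ is bounded in $L^2$ for fixed $N$ and $T$. Hence, along a subsequence, every $u_N^{(j)}$ converges locally uniformly, and $u^{(j)}\to u$ in $L^9_{loc}$. The limit solves \eqref{eq} and obeys the same bounds. Each $u_N$ is continuous in time with values in $L^2$, so $u\in C(I:\dot H^{1/6})$ and $u(0)=u_0$.

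This proves (i) and (ii). The $H^s$ bound in (iii) follows from \eqref{env2} and the conservation of the $L^2$ norm for $u^{(j)}$.

\medskip\noindent\underline{Step 4. Low frequencies}.
In this step and in Proposition \ref{V2}, $u$ is a smooth solution satisfying \eqref{H}, and $M$ is a number with $\|u(0)\|_{L^2}\le M$ and $\sup_Nd_N\le M$. Then $c_n\le\min(A,n^{1/6}M)$ and $d_n\le\min(M,An^{-1/6})$, so
\begin{equation}\label{sum}
\sum_nc_nd_n^2\lesssim M^2.
\end{equation}
The next estimate does not follow by summing \eqref{trans}.

\begin{lemma}\label{lowsum}
If $v=u_{\le\delta K}$ and the high factor $\psi$ is formed from $u$, then $\|v\psi\|_2\lesssim MK^{-1/2}d_K$, uniformly under translations of the factors.
\end{lemma}

\begin{proof}
By \eqref{trans} we may discard any fixed number of dyadic blocks of $v$. So it suffices to bound $\|f\bar g\|_2$, uniformly in $n_0$, where $f$ is a translate of $u_K^+$ and
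\[
g=\sum_{n_0\le n\le K/C}u_n^+
\]
with $C$ a large absolute constant. We have $\|g\|_{L^\infty L^2}\le M$. The functions $K^{-l}\p_x^lg$, $0\le l\le2$, are low factors of size $\lesssim K^{1/6}M$.

Expand the source $\p_t\rho^j[g]-\p_x\rho^{j+1}[g]$ into terms that are bilinear in $u_{n'}$ and $\p_xP_n(u^4)$. When $1/4\le n/n'\le4$, the terms $(n,n')$ and $(n',n)$ together have a symmetric symbol, and we apply Proposition \ref{law}. Every other term has spectrum in $|\xi|\sim\max(n,n')$. It can therefore be written as $\max(n,n')^j\p_xR_{n,n'}$, where $R_{n,n'}$ is $\min(1,n/n')$ times an average of products of translates of $u_{n'}$ and $P_n(u^4)$. We put these terms in the flux.

Now argue as for \eqref{mor}, using Proposition \ref{law} for $f$, and \eqref{sum}. Since the spectrum of $f\bar g$ lies in $[K/4,2K]$, we obtain
\[
K\|f\bar g\|_2^2\lesssim M^2d_K^2+K\sum\Big|\iint XY\Big|.
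\]
Here $X$ is as before, at frequency $K$, and is always bounded by averages of $|\psi|^2$. There are three kinds of terms.

If $Y$ is $n^{-1}$ times a quintic term at frequency $n$, then \eqref{quintic} and \eqref{trans} give a contribution $\lesssim c_n^3d_n^2d_K^2$. We sum this by \eqref{sum}.

If $Y=K^{-1}R_{n,n'}$, then Lemma \ref{basic}(e) and \eqref{quartic} bound the contribution by
\[
\min(1,n/n')\|u_{n'}\psi^2\|_2\|P_n(u^4)\|_2\lesssim\min(1,n/n')(n'/K)^{1/6}M^2d_K^2.
\]
The sum over $n,n'\le K$ is $\lesssim M^2d_K^2$.

If $Y$ is quadratic in $g$, then $KX$ is a quintic term, bounded by averages of $|v|^3|\psi|^2+|\psi|^5$. With $\tilde g=K^{-l}\p_x^lg$, Lemma \ref{basic} bounds the contribution by
\[
\|v\|_\infty^2\iint|v||\tilde g|^2|\psi|^2+\|\psi\|_\infty\|\tilde g\psi^2\|_2^2\lesssim M^2d_K^2.\qedhere
\]
\end{proof}

\medskip\noindent\underline{Step 5. Strichartz estimates and part (iii)}.
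For $f\in C(I:L^2)$ let $\|f\|_{V^p}$ be the sum of $\|f\|_{L^\infty L^2}$ and the $p$-variation of $t\mapsto e^{it\p_x^2}f(t)$ in $L^2$. The Strichartz estimate for free waves and the embedding $V^3\subset U^4$ (see \cite[Section 2]{HHK}) give
\begin{equation}\label{str}
\|f\|_{L^4L^\infty}\lesssim\|f\|_{V^3}\lesssim\|f\|_{V^2}^{2/3}\|f\|_{L^\infty L^2}^{1/3}.
\end{equation}

\begin{proposition}\label{V2}
Let $\Theta_N=MN^{1/2}d_N^2$. Then
\[
\|u_N^+\|_{V^2}+\|u_N^+\|_{L^4L^\infty}\lesssim(1+\Theta_N)^3d_N.
\]
\end{proposition}

\begin{proof}
Put $E_N=\|u_N^+\|_{V^2}/d_N$. Since $u$ is smooth, $\sup_NE_N<\infty$. By duality, $d_N$ times the $2$-variation is the supremum of
\[
\Big|\sum_j\int_{J_j}\int\bar\varphi_j\,\p_xP_N(u^4)\,dxdt\Big|
\]
over partitions $\{J_j\}$ of $I$ and free waves $\varphi_j$ with spectra in $[N/2,2N]$ and $\sum\|\varphi_j(0)\|_{L^2}^2\le d_N^2$.

Replace $1_{J_j}$ by $\zeta_j(t)=\min(1,N^2\operatorname{dist}(t,\R\setminus J_j))$. By \eqref{quartic} the error is $\lesssim d_N^2$. The function $\varphi=\sum\zeta_j\varphi_j$ vanishes at the ends of $I$, and
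\[
\|S\varphi\|_2\lesssim Nd_N,\qquad\|\varphi\|_{L^4L^\infty}\lesssim d_N.
\]
Summing squares over $j$ shows that \eqref{H} remains true if the translates of $\varphi$ are counted among the $N$-waves. So the estimates of section 2 apply to $\varphi$.

By \eqref{hh} we may replace $u^4$ by $(u_{\le C_0N})^4$. This leaves an integral $N\iint\Lambda_b^N(\bar\varphi,u,u,u,u)$ with a fixed $b$. Pieces with $\Xi(\xi^0)\ne0$ contribute zero. Types I and IV contribute $\lesssim d_N^2$, by \eqref{tI} and \eqref{tIV}. So does type III, by the identity used in Proposition \ref{law} and the bound on $S\varphi$; there are no boundary terms. For type II, Lemma \ref{lowsum} and \eqref{str} give the bound
\[
N\|v\psi\|_2\|\psi'\|_{L^\infty L^2}\|\psi''\|_{L^4L^\infty}\|\varphi\|_{L^4L^\infty}\lesssim\Theta_Nd_N^2\max_{N'\sim N}E_{N'}^{2/3}.
\]
Thus $E_N\lesssim1+\Theta_N\max_{N'\sim N}E_{N'}^{2/3}$. As $\Theta_{N'}\sim\Theta_N$, the finite number $E=\sup_N(1+\Theta_N)^{-3}E_N$ satisfies $E\lesssim1+E^{2/3}$. Hence $E\lesssim1$, and \eqref{str} completes the proof.
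\end{proof}

Now let $u_0$ be as in (iii) and $M=\|u_0\|_{L^2}$. The $V^2$ bound holds for the approximations of Step 3, uniformly in $j$ and $T$, and it passes to weak limits. A function of finite $2$-variation on $[0,\infty)$ has a limit at infinity. So $e^{-t\p_xD_x}u_N(t)$ converges in $L^2$ for each $N$.

The high frequency tails of $u(t)$ are small in $H^s$, uniformly in $t$, by \eqref{env2}. For the low frequencies, \eqref{source}, Proposition \ref{law} and \eqref{quintic} give
\[
\|u_N(t)\|_{L^2}^2\le\|P_Nu_0\|_{L^2}^2+Cc_Nd_N^2,
\]
first for the approximations and then for $u$. By \eqref{sum} the low frequency tails are uniformly small as well. Hence $e^{-t\p_xD_x}u(t)$ converges in $H^s$, and Theorem \ref{Th1} is proved.

\begin{remark}\label{picard}
Let $z=e^{t\p_xD_x}u_0$ with $\|u_0\|_{H^s}\le1$ and $1/4\le s\le2$. Then \eqref{H} and the conclusion of Lemma \ref{lowsum} hold for $z$ by \eqref{free}, and $\Theta_N\lesssim1$. The proof of Proposition \ref{V2}, together with \eqref{quartic} for $N\le1$, gives
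\[
\sup_{0\le t\le1}\Big\|\int_0^te^{(t-t')\p_xD_x}\p_x(z^4)(t')\,dt'\Big\|_{H^s}\le C.
\]
One would find the growth $N^{1-3s}$, and hence the exponent $1/3$, by counting the interaction $(N,N,N,N)\to4N$ as resonant. That interaction has type III, and its phase has size $12N^2$.
\end{remark}

\section{Proof of Theorem \ref{Th2}}

Fix $\phi\in H^s$. We first find $r\in(0,1)$ and $T>0$ such that the flow on $[0,T]$ is Lipschitz on the smooth data within distance $r$ of $\phi$ in $H^s$. Let $u_0\ne\tilde u_0$ be two such data, with solutions $u,\tilde u$, and set
\[
w=\frac{r(u-\tilde u)}{\|u_0-\tilde u_0\|_{H^s}},\qquad\cZ=\{u,\tilde u,w\},\qquad d=d[u_0]+d[\tilde u_0]+d[w(0)].
\]
Then $\|w(0)\|_{H^s}=r$ and
\[
\p_tw-\p_xD_xw+\p_x\big(w(u^3+u^2\tilde u+u\tilde u^2+\tilde u^3)\big)=0.
\]
Since $s\ge1/4$, we can choose $A=A(\|\phi\|_{H^s})$ to bound $\|c_N\|_{\ell^2}$, $\sup_N(1+N^{1/4})d_N$ and the $L^2$ norms of the three data. Let $\epsilon=\epsilon(A)$. By \eqref{env2} and the subadditivity of $d[\,\cdot\,]$, there is $N_0\ge1$ such that, for all small $r$,
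\begin{equation}\label{tail}
\sum_{N\ge N_0}c_N^2\le\epsilon^2,\qquad\sup_{N\ge N_0}N^{1/2}d_N^2\le\epsilon.
\end{equation}
We shall take $r$ and $T$ small in terms of $A$ and $N_0$. Then \eqref{small} holds, so $u$ and $\tilde u$ exist on $I$. Since $\Theta_N\lesssim1$, Proposition \ref{V2} gives
\begin{equation}\label{str2}
\|u_N^+\|_{L^4L^\infty}+\|\tilde u_N^+\|_{L^4L^\infty}\lesssim d_N.
\end{equation}
To apply Proposition \ref{close} to $\cZ$, we assume \eqref{H} and show that $w$ is $\epsilon$-conservative.

\medskip\noindent\underline{Low factors}.
Let $1\le n\le N_0$, $T\le N_0^{-2}/2$, and $z\in\cZ$. By \eqref{quartic},
\begin{equation}\label{mn}
m_n(z):=\|z(0)\|_{L^2}+\|\p_tz_{\le n}\|_{L^1L^2}\lesssim\|z(0)\|_{L^2}+nT^{1/2}.
\end{equation}
Let $\psi$ be a high factor at scale $N>C_2N_0$, where $C_2$ is a large absolute constant. Consider the free wave of norm $d_n$ whose Fourier transform at $t=0$ is a multiple of $1_{[n/2,n]}$. Its modulus is $\gtrsim n^{1/2}d_n$ for $|x|\le1/(2n)$ and $t\in I$. By \eqref{trans},
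\[
\|\psi\|_{L^2(Q\times I)}\lesssim(nN)^{-1/2}d_N
\]
for every interval $Q$ of length $1/n$. For a partition of $\R$ into such intervals, the inequalities of Sobolev and Bernstein give $\sum_Q\sup_{Q\times I}|z_{\le n}|^2\lesssim n\,m_n(z)^2$. Therefore
\begin{equation}\label{box}
\|z_{\le n}\psi\|_2\lesssim m_n(z)N^{-1/2}d_N,\qquad\|z_{\le n}\|_\infty\lesssim n^{1/2}m_n(z).
\end{equation}

Use this with $n=1$, and use \eqref{trans} and $\sum_{n>1}d_n\lesssim1$ for the other blocks. This gives
\begin{equation}\label{low1}
\|z_{\le\delta N}\psi\|_2\lesssim N^{-1/2}d_N,\qquad z\in\cZ.
\end{equation}
By \eqref{mn} we can take $r$ and $T$ so small that $N_0^{1/6}m_{N_0}(w)\le\epsilon$. Apply \eqref{box} to $w_{\le N_0}$, and Lemma \ref{basic}(d) with \eqref{tail} to the other blocks. This gives
\begin{equation}\label{low2}
\iint|w_{\le\delta N}|^3|\psi|^2\lesssim\epsilon^3N^{-1}d_N^2.
\end{equation}

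\medskip\noindent\underline{The conservation laws for $w$}.
For $N\le C_2N_0$ we use \eqref{short}, taking $T$ small. For $N>C_2N_0$, \eqref{hh} reduces the source to forms $iN\Lambda_\sigma^N(w,w,z^3,z^4,z^5)$ with $z^j\in\{u,\tilde u\}$. Here $\sigma$ is given by \eqref{sigma} with $\frac12\sum_{j=1}^2$ in place of $\frac15\sum_{j=1}^5$.

Pieces with $\Xi(\xi^0)\ne0$ and pieces of types III and IV were treated in Proposition \ref{law} without using any cancellation in $\sigma$. Those arguments apply unchanged. Three cases remain.

In a piece of type I in which both copies of $w$ are high, we still have $\sigma(\kappa,-\kappa,0,0,0)=0$. So the earlier argument applies.

In any other piece of type I, one of the low factors is $w_{\le\delta N}$. By \eqref{low2}, Lemma \ref{basic}(d) and H\"older's inequality, the piece has $L^1$ norm $\lesssim\epsilon d_N^2$.

In a piece of type II, at least two high factors $\psi'',\psi'''$ come from $u$ or $\tilde u$. By \eqref{low1}, \eqref{str2} and \eqref{tail}, its $L^1$ norm is controlled by
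\[
N\|v\psi\|_2\|\psi'\|_{L^\infty L^2}\|\psi''\|_{L^4L^\infty}\|\psi'''\|_{L^4L^\infty}\lesssim N^{1/2}d_N^4\le\epsilon d_N^2.
\]

Thus $w$ is $\epsilon$-conservative, and \eqref{H} holds for $\cZ$ on $I$. With \eqref{env2} and \eqref{mn} this gives $\|w\|_{L^\infty H^s}\le C(\|\phi\|_{H^s})$, that is,
\[
\|u-\tilde u\|_{L^\infty H^s}\le Cr^{-1}\|u_0-\tilde u_0\|_{H^s}.
\]
So the flow has a unique Lipschitz extension near $\phi$. The limits solve \eqref{eq} because $H^{1/4}\subset L^4$.

\medskip\noindent\underline{The time of existence}.
The numbers $r$ and $T$ above depend only on bounds for $\|\phi\|_{H^s}$ and $d[\phi]$. If $\|\phi\|_{H^{1/4}}<R$, the envelope $d[\phi]$ satisfies $\|c_N\|_{\ell^2}\le CR$ and $c_N\le CRN^{-1/12}$. Hence \eqref{small} holds on an interval $[0,T(R)]$. If $\|\phi\|_{\dot H^{1/6}}<\epsilon_0$, it holds on every interval.

On such an interval, the approximations of Step 3 and their limit remain dominated by $5d[\phi]$ and bounded in $H^s$. We can therefore iterate the local result with a fixed time step. Finitely many steps prove Theorem \ref{Th2}.

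\section{Proof of Theorem \ref{Th3}}

We compare a wave packet on a zero background with the same packet on a small plateau. The method is the small dispersion analysis of Christ, Colliander and Tao \cite{CCT}.

Fix $a>0$, $\lambda\ge1$ and $\eta\in\{0,\lambda^{-2}\}$, and let $N\to\infty$. Implicit constants may depend on $a$ and $\lambda$. If $u(x,t)=U(X,\tau)$ with $X=Nx$ and $\tau=Nt$, then \eqref{eq} reads
\begin{equation}\label{resc}
\p_\tau U-N\p_XD_XU+\p_X(U^4)=0.
\end{equation}
Set
\[
\mu=a^{-2}\lambda^2N^{2s-1},\qquad h=N\mu^2,\qquad Y=\mu(X+2N\tau),\qquad\vartheta=X+N\tau.
\]
Since $0<s<1/4$, we have $N\mu\sim N^{2s}\to\infty$ and $h\to0$. Let $\Psi(Y,\tau)$ solve
\begin{equation}\label{nls}
\p_\tau\Psi+ih\p_Y^2\Psi+i(4\eta^3+12\eta|\Psi|^2)\Psi=0,\qquad\Psi(Y,0)=\lambda\chi(Y).
\end{equation}
As $h\to0$, energy estimates in weighted Sobolev spaces (see \cite[Section 2]{CCT}) show that
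\begin{equation}\label{ode}
\Psi\to\lambda\chi\exp\big(-i\tau(4\eta^3+12\eta\lambda^2\chi^2)\big)
\end{equation}
in every Schwartz seminorm, uniformly for $0\le\tau\le1$.

Expand $(\eta+2\operatorname{Re}(\Psi e^{i\vartheta}))^4=\sum_{|j|\le4}F_je^{ij\vartheta}$. Then $F_1=(4\eta^3+12\eta|\Psi|^2)\Psi$. Define
\[
U^{\rm ap}=\eta\,\chi\Big(\frac X{4N}\Big)+2\operatorname{Re}\Big(\Psi e^{i\vartheta}+\sum_{j=2}^4\frac{F_j}{N(j-1)}e^{ij\vartheta}\Big).
\]
For $j\ge1$ and a Schwartz profile $b(Y,\tau)$ we have, up to errors smaller than any power of $1/N$,
\[
(\p_\tau-N\p_XD_X)(be^{ij\vartheta})=\big(\p_\tau b+ih\p_Y^2b+2N\mu(1-j)\p_Yb+iNj(1-j)b\big)e^{ij\vartheta}.
\]
Also $\chi(X/(4N))=1$ when $|Y|\le2N\mu$ and $0\le\tau\le1$. So the plateau may be replaced by $\eta$, with the same accuracy, in any term that contains a profile.

Insert $U^{\rm ap}$ in \eqref{resc}. The leading term of the first harmonic cancels by \eqref{nls}. Those of the harmonics $2,3,4$ cancel against the correctors. The remaining terms are of two kinds: Schwartz profiles in $Y$ with amplitude $O(\mu)$, and terms involving only the plateau, whose $H^2$ norm is $O(N^{-1/2})$. Hence the residual is $O(\mu^{1/2})$ in $H^2(dX)$.

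Let $U$ solve \eqref{resc} with datum $\eta\chi(X/(4N))+2\lambda\chi(\mu X)\cos X$, and put $W=U-U^{\rm ap}$. Then $\|W(0)\|_{H^2}\lesssim\mu^{1/2}$. The operator $N\p_XD_X$ is skew-adjoint and $U^{\rm ap}$ is bounded in $W^{3,\infty}$, so the $H^2$ energy estimate gives
\[
\frac d{d\tau}\|W\|_{H^2}\lesssim\|W\|_{H^2}+\|W\|_{H^2}^4+\mu^{1/2}.
\]
For large $N$ it follows that $U$ exists on $[0,1]$ and $\|W\|_{H^2}\lesssim\mu^{1/2}$. In the variable $x$, both $W$ and the correctors tend to zero in $H^s$.

For a Schwartz profile $b$,
\[
\|2\operatorname{Re}(b(Y)e^{i\vartheta})\|_{H^s(dx)}\to\sqrt2\,a\lambda^{-1}\|b\|_{L^2}.
\]
Let $u$ and $\tilde u$ correspond to $\eta=\lambda^{-2}$ and $\eta=0$. Their data have $H^s$ norm at most $C(a+\lambda^{-2})+o(1)$ and differ by $\lambda^{-2}\chi(x/4)$. On the other hand, \eqref{ode} gives
\[
\liminf_{N\to\infty}\|(u-\tilde u)(1/N)\|_{H^s}\ge\sqrt2\,a\big\|\chi\big(e^{-i(4\lambda^{-6}+12\chi^2)}-1\big)\big\|_{L^2}-C\lambda^{-2},
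\]
with $C$ absolute. As $\lambda\to\infty$ the right side tends to a positive absolute multiple of $a$. Take $\lambda_j\to\infty$, then $N_j$ large enough, and $t_j=1/N_j$. This proves Theorem \ref{Th3}.

\end{document}
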